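\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,xspace}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{informaltheorem}{Informal Theorem}

\newcommand{\newclass}[2]{\newcommand{#1}{{\text{\upshape\sffamily #2}}\xspace}}
\newclass{\NP}{NP}
\newclass{\PLS}{PLS}
\newclass{\CLS}{CLS}
\newclass{\PPAD}{PPAD}
\newclass{\UEOPL}{UEOPL}
\newcommand{\newprob}[2]{\newcommand{#1}{{\text{\upshape\scshape #2}}\xspace}}
\newprob{\ueopl}{UEoPL}
\newprob{\few}{FewEoPL}
\newprob{\JC}{JordanCurve}
\newprob{\MC}{MountainClimb}
\newprob{\Cake}{CakeCutting}
\newcommand{\eps}{\varepsilon}
\newcommand{\range}[2]{\llbracket #1,#2\rrbracket}

\title{On Cutting Cakes and Climbing Mountains}
\author{Claude}
\date{Autonomous unpublished manuscript}

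\begin{document}
\maketitle

\begin{abstract}
We study connected $\eps$-envy-free cake-cutting for three agents with general (non-monotone) valuations. Hollender, Maystre, and Risse recently showed that this problem is \UEOPL-hard and needs a number of queries polynomial in $1/\eps$. We prove that it is \PPAD-complete and that its deterministic query complexity is $\Theta(1/\eps)$.

The query bound holds for identical agents, but \PPAD-hardness needs three different valuations unless $\PPAD\subseteq\PLS$. As soon as two agents agree, the problem lies in $\CLS=\PPAD\cap\PLS$, and so does the Jordan curve problem of Adler, Daskalakis, and Demaine. For these two problems we also strengthen the known \UEOPL-hardness, and show that neither lies in \UEOPL in the black-box model.
\end{abstract}

\section{Introduction}

A cake, modeled by $[0,1]$, is to be cut into one interval per agent so that nobody prefers the piece of somebody else. Such a connected envy-free division exists whenever the valuations are continuous and nonnegative~\cite{Str80,Woo80,Su99}. The following is known about finding one up to an error $\eps$.
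\begin{itemize}
\item For monotone valuations there are efficient algorithms for up to five agents~\cite{DQS12,HR25,MS26,FHLT26}. The problem is \UEOPL-hard for seven additive agents and \PPAD-complete for thirteen~\cite{MS26}. See~\cite{KRS26} for an unbounded number of agents.
\item For general valuations, two agents can cut and choose, whereas the problem is \PPAD-complete for four agents, even identical ones~\cite{HR25}.
\item For three agents with general valuations, Hollender, Maystre, and Risse~\cite{HMR26} proved \UEOPL-hardness and an $\eps^{-\Omega(1)}$ query lower bound, both for identical agents. The known upper bounds are membership in \PPAD and $O(1/\eps)$ queries~\cite{DQS12}.\footnote{The lower bounds of~\cite{DQS12} concern preferences that may depend on the whole division. They do not apply when the value of a piece depends only on that piece.}
\end{itemize}
Our main result closes both gaps for three agents.

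\begin{informaltheorem}
Envy-free cake-cutting with three agents is \PPAD-complete. Its deterministic query complexity is $\Theta(1/\eps)$, even if the agents are identical.
\end{informaltheorem}

The lower bounds of~\cite{HMR26} come from the Jordan curve problem, which asks for a common point of two curves that join opposite corners of a square. Adler, Daskalakis, and Demaine~\cite{ADD16} placed this problem in \PPAD and asked for its complexity, and \cite{HMR26} ask whether it lies in \PLS. It does. Our \PPAD-hardness proof therefore has to take another route, and has to use three different valuations.

\begin{informaltheorem}
The Jordan curve problem lies in \CLS. So does cake-cutting with three agents, two of whom have the same valuation.
\end{informaltheorem}

Thus neither problem is \PPAD-hard unless $\PPAD\subseteq\PLS$, an inclusion that is false in the black-box model~\cite{BM04}. One might then guess that \UEOPL is the right class for them. In the black-box model this is false too.

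\begin{informaltheorem}
The Jordan curve problem and cake-cutting with three identical agents are hard for the variant of \ueopl that tolerates polynomially many parallel lines. Neither has an efficient black-box reduction to \ueopl.
\end{informaltheorem}

Each outer piece sees only one cut, so an agent compares the outer pieces through a difference $a_i(x)-b_i(y)$. In an envy-free division the median of the three differences vanishes. Medians are a classical tool for three monotone agents~\cite{Str80,FHLT26}; we use them for hardness. With three different agents, the zero set of the median can trace non-crossing arcs on both sides of a line, which suffices to encode Sperner's lemma. With two equal agents, the zero set is that of a single difference $a(x)-b(y)$, the set studied in the mountain climbing theorem~\cite{Hom52,Whi66}. This set has a recursive structure that local search can exploit. A precedent for the gap between the two cases is the result of Nguyen and Cook~\cite{NC12} that the Jordan curve theorem for a simple curve, given as a sequence of edges, is provable in a theory that cannot count.

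We do not determine whether the case of identical agents, or the Jordan curve problem, is \CLS-hard. We also leave open the exact randomized query complexity.

\section{Preliminaries}

We write $\range{a}{b}=\{a,\dots,b\}$ and $[N]=\range{1}{N}$.

\subsection{Cake cutting}

We use the model of~\cite{HR25,HMR26}. Agent $i$ has value $v_i(s,t)\in[0,1]$ for the interval $[s,t]$, with $v_i(s,t)=0$ if $t\le s$. The valuations are $L$-Lipschitz with respect to the $\ell_1$-norm, and dividing the $v_i$ and $\eps$ by $L$ lets us assume $L=1$. A division consists of cuts $s\le t$ and a bijection between the three agents and the pieces $[0,s]$, $[s,t]$, $[t,1]$. It is \emph{$\eps$-envy-free} if no agent values another piece more than $\eps$ above its own. We call the problem of finding such a division \Cake.

\paragraph{Query complexity.} A query returns one value $v_i(s,t)$. Deng, Qi, and Saberi~\cite{DQS12} showed that $O(1/\eps)$ deterministic queries suffice for three agents.

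\paragraph{Computational complexity.} The valuations are given by polynomial-time procedures with rational outputs, and $\eps$ is given in binary. The problem lies in \PPAD~\cite{DQS12,HR25}. Our proofs apply whether Lipschitz continuity is a promise or its violations are accepted as solutions.

\subsection{The \JC and \MC problems}

An instance of \JC consists of circuits $R,B\colon[M]\to\range{0}{D-1}^2$. The red curve $R$ should lead from $(0,0)$ to $(D-1,D-1)$, and the blue curve $B$ from $(0,D-1)$ to $(D-1,0)$, by steps of $\ell_1$-length at most $1$. A solution is a wrong endpoint, a step that is too long, or a pair $(i,j)$ with $R(i)=B(j)$.

An instance of \MC consists of circuits for two \emph{profiles} $a,b\colon\range{0}{n}\to\range{0}{H}$ and a \emph{coloring} $\chi\colon\range{0}{n}^2\to\{\pm1\}$. We require
\[
a(0)=b(0)=0,\qquad a(n)=b(n)=H,\qquad \chi(0,0)=+1,\qquad \chi(n,n)=-1,
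\]
and that all other values of $a$ and $b$ lie in $\range{1}{H-1}$. These conditions can be enforced syntactically. Profiles are always extended to $[0,n]$ by linear interpolation. A \emph{cell} is a unit square of the grid, and it is \emph{bichromatic} if both colors occur among its corners. A solution is a bichromatic cell $[x,x+1]\times[y,y+1]$ such that the ranges $a([x,x+1])$ and $b([y,y+1])$ intersect.

\subsection{End of potential line with few lines}

Consider nodes $(h,j)\in[N]^2$, where $h$ is the \emph{level}. Circuits $S$ and $P$ give each node a successor pointer and a predecessor pointer in $[N]\cup\{\bot\}$. There is an edge from $(h,j)$ to $(h+1,j')$ if $S(h,j)=j'$ and $P(h+1,j')=j$. A node is \emph{active} if it has an outgoing edge, and $(1,1)$ is the \emph{root}. In the problem \few we are also given $k\ge1$ in unary, and the solutions are:
\begin{enumerate}
\item the root, if it is inactive;
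\item a \emph{sink}, that is, an inactive node with an incoming edge;
\item a \emph{source}, that is, an active node other than the root with no incoming edge;
\item any $k+1$ distinct active nodes on one level.
\end{enumerate}
The case $k=1$ is \ueopl, which defines the class \UEOPL~\cite{FGMS20,GHJ24b}. Omitting the last solution type gives a complete problem for $\CLS=\PPAD\cap\PLS$~\cite{FGHS23,GHJ24a}.

In a \emph{black-box reduction} of depth $d$, decision trees of depth $d$ compute each entry of the new instance and translate each of its solutions back. The reduction is \emph{efficient} if $d$ and the logarithm of the new size are polylogarithmic in the old size. All our reductions run in polynomial time and are efficient black-box reductions (for \few, when $k$ is polylogarithmic in $N$).

\section{A Connection Between \MC and \Cake}

The following theorem collects our results.

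\begin{theorem}\label{thm:main}
For \Cake with three agents:
\begin{enumerate}
\item[(a)] The problem is \PPAD-complete.
\item[(b)] If two agents have the same valuation, it lies in \CLS.
\item[(c)] Its deterministic query complexity is $\Theta(1/\eps)$, also for identical agents.
\item[(d)] For identical agents it is \few-hard and has no efficient black-box reduction to \ueopl.
\end{enumerate}
Moreover, \JC lies in \CLS and has both properties in (d).
\end{theorem}

Part (a) is Theorem~\ref{thm:ppad}. The remaining parts follow from Theorems~\ref{thm:pls}, \ref{thm:query}, \ref{thm:few} and~\ref{thm:sep}, the upper bounds of~\cite{DQS12}, and the next theorem.

\begin{theorem}\label{thm:equiv}
\MC is equivalent to \Cake with three identical agents, and to \Cake with three agents of whom two are identical. Furthermore, \JC reduces to \MC.
\end{theorem}

We first prove a lemma that also covers different agents. A \emph{landscape} consists of profiles $a_i,b_i\colon\range{0}{n}\to\mathbb Z$ for $i\in[3]$, where $n\ge2$, and a coloring $\chi$ with $\chi(0,0)=+1$ and $\chi(n,n)=-1$. For $i\in\{1,2\}$ we require that $a_i(0)=b_i(0)<a_i(n)=b_i(n)$, and that all other values of $a_i$ and $b_i$ lie strictly between these two numbers. Put
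\[
d_i(x,y)=a_i(x)-b_i(y),\qquad \mu=\operatorname{median}(d_1,d_2,d_3).
\]

\begin{lemma}\label{lem:cake}
Consider a landscape whose profiles take values in $[-H,H]$, where $H\ge n$, and change by at most $\lambda\ge1$ per step. There are $O(\lambda)$-Lipschitz valuations $v_1,v_2,v_3$ such that, for $\eps=1/(4000H)$, the cuts of any $\eps$-envy-free division determine a bichromatic cell containing a point with $|\mu|<1$. Each value $v_i(s,t)$ is efficiently computable from $O(1)$ entries of the landscape. If the three pairs of profiles coincide, then so do the valuations.
\end{lemma}

\paragraph{High-level idea.} As in~\cite{HR25,HMR26}, the value of a piece stays close to its length, which confines the cuts to a neighborhood of $(1/3,2/3)$. There the outer pieces are worth $a_i(x)$ and $b_i(y)$. The middle piece sees both cuts, and we choose its value so that envy-freeness forces both $\mu$ and the interpolated color to be close to zero.

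\paragraph{Construction of the valuations.} For $x\in\mathbb R$ let $\bar x$ be the nearest point of $[0,n]$, and let $x'=x-\bar x$. Extend the profiles to $\mathbb R$ by $a_i(x)=a_i(\bar x)+x'$ and $b_i(y)=b_i(\bar y)+y'$. This also extends $d_i$ and $\mu$. Let $\tilde\chi$ be the bilinear interpolation of $\chi$, and put
\begin{align*}
\varphi(x,y)&=\tilde\chi(\bar x,\bar y)-x'-y'-\max(x',y'),\\
m_i(x,y)&=\max\big(a_i(x)-\mu(x,y),\ b_i(y)+\mu(x,y)\big)+\varphi(x,y).
\end{align*}
Since $|\mu-(x'-y')|\le2H$, the maximum defining $m_i$ is within $3H$ of $\max(x',y')$. Hence $|m_i+x'+y'|\le3H+1$, and the functions
\[
\hat a_i(x)=a_i(x)-x,\qquad \hat b_i(y)=b_i(y)-y,\qquad \hat m_i(x,y)=m_i(x,y)+x+y
\]
are bounded by $6H$ in absolute value. They are also $O(\lambda)$-Lipschitz.

Let $\delta=1/(1000H)$, $X(s)=(s-\frac13)/\delta$ and $Y(t)=(\frac23-t)/\delta$. Let $\beta(r)=\min(1,\max(0,2-20|r|))$, which is $1$ for $|r|\le\frac1{20}$ and $0$ for $|r|\ge\frac1{10}$. For $s\le t$ define
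\begin{align*}
v_i(s,t)=t-s&+\delta\,\beta(s)\,\beta(t-\tfrac13)\,\hat a_i(X(t))
+\delta\,\beta(s-\tfrac23)\,\beta(t-1)\,\hat b_i(Y(s))\\
&+\delta\,\beta(s-\tfrac13)\,\beta(t-\tfrac23)\,\hat m_i(X(s),Y(t)).
\end{align*}
The three correction terms have disjoint supports, on which $t-s\in[\frac2{15},\frac8{15}]$, and each is at most $0.006$ in absolute value. So $v_i$ takes values in $[0,1]$, vanishes on empty pieces, and is $O(\lambda)$-Lipschitz.

\paragraph{Correctness.} Fix an $\eps$-envy-free division with cuts $s\le t$, and let $(x,y)=(X(s),Y(t))$.

\begin{claim}\label{clm:small}
At $(x,y)$ we have $|\mu|\le\frac12$ and $|\varphi|\le\frac34$.
\end{claim}

\begin{proof}
The lengths of any two pieces differ by at most $0.012+\eps$, so $s$ and $t$ are within $\frac1{20}$ of $\frac13$ and $\frac23$. Thus agent $i$ values the three pieces at $\frac13+\delta a_i$, $\frac13+\delta m_i$ and $\frac13+\delta b_i$. Put $\eta=\eps/\delta=\frac14$, and let $\ell$, $j$, $r$ be the agents who receive the left, middle and right piece.

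Agent $r$ satisfies $b_r\ge m_r-\eta\ge b_r+\mu+\varphi-\eta$, and agent $\ell$ satisfies $a_\ell\ge m_\ell-\eta\ge a_\ell-\mu+\varphi-\eta$. Together these give
\begin{equation}\label{eq:outer}
\varphi+|\mu|\le\eta .
\end{equation}
Agent $j$ satisfies
\begin{equation}\label{eq:middle}
m_j\ge\max(a_j,b_j)-\eta .
\end{equation}
Suppose $\mu>\eta$. Since $d_r\le\eta$ and $\mu$ is the median, $d_j\ge\mu$. Then $m_j\le a_j+\varphi$, so $\varphi\ge-\eta$ by \eqref{eq:middle}, and $\mu\le2\eta$ by \eqref{eq:outer}. The case $\mu<-\eta$ is symmetric, using $d_\ell\ge-\eta$. Hence $|\mu|\le2\eta$. Finally, $m_j\le\max(a_j,b_j)+|\mu|+\varphi$, so \eqref{eq:middle} and \eqref{eq:outer} give $-3\eta\le\varphi\le\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cake}]
We output a cell containing $(\bar x,\bar y)$. If $(x,y)\in[0,n]^2$, then $|\tilde\chi(x,y)|<1$ and $|\mu(x,y)|<1$ by Claim~\ref{clm:small}, as required.

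Suppose $x<0$. If $y\ge1$, then $d_1,d_2<-1$, which contradicts $|\mu|\le\frac12$. So $y<1$, and the cell is $[0,1]^2$. As $x',y'\le0$, we get $\tilde\chi(\bar x,\bar y)\le\varphi<1$. Since $\chi(0,0)=+1$, the cell is bichromatic, and it contains the point $(0,0)$, where $\mu=0$. The case $y<0$ is the same. If $x>n$ or $y>n$, the same argument with all signs reversed applies to the cell $[n-1,n]^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
\emph{From \MC to identical agents.} Apply Lemma~\ref{lem:cake} with $a_i=a$ and $b_i=b$. The two ranges in the resulting cell have integer endpoints and are at distance less than $1$, so they intersect.

\emph{From two identical agents to \MC.} Let $v$ be the shared valuation. It suffices to find three pieces whose $v$-values are within $\eps$ of each other, because the third agent can then choose first. Let $n=\lceil10/\eps\rceil$. Put $V(s,t)=1+\lfloor nv(s,t)\rfloor$ if $s<t$, and $V(s,t)=0$ otherwise, so that $0\le V-nv\le1$. For $x,y\in\range{0}{n}$ let
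\[
a(x)=V(0,\tfrac xn),\qquad b(y)=V(1-\tfrac yn,1),\qquad m(x,y)=V(\tfrac xn,1-\tfrac yn),
\]
and let $\chi(x,y)=+1$ if and only if $m(x,y)>\max(a(x),b(y))$. Add a last row and column of color $-1$, with $a(n+1)=b(n+1)=n+2$.

A solution cell has a corner $(x,y)$ of color $+1$. There $m>0$, so $x+y<n$. Thus this corner describes a division, and the cell avoids the added row and column. Across the cell, $a$ and $b$ change by at most $2$, and $m$ by at most $3$. At $(x,y)$ we therefore have $|a-b|\le4$ and $0<m-\max(a,b)\le5$. So the three $v$-values differ by at most $10/n\le\eps$.

\emph{From \JC to \MC.} We may assume that the endpoints of the curves are correct. For $x,y\in[M]$ let $a(x)=R_1(x)+1$ and $b(y)=B_1(y)+1$, where subscripts denote coordinates. Extend both profiles by the value $0$ at time $0$ and the value $D+1$ at time $M+1$, and let the curves rest at their endpoints at these two times. Let $\chi(x,y)=+1$ if and only if $R_2(x)<B_2(y)$. For a solution cell, the segments $R(x)R(x+1)$ and $B(y)B(y+1)$ have intersecting projections on both axes. Unless one of the steps is too long, both segments are axis-parallel of length at most $1$, and so they share an endpoint.
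\end{proof}

\section{A Lower Bound for Three Different Agents}

\begin{theorem}\label{thm:ppad}
\Cake with three agents is \PPAD-hard, and hence \PPAD-complete.
\end{theorem}

We reduce from the following problem. A circuit computes $\kappa\colon\range{0}{N}^2\to\{0,1,2\}$, where $N\ge3$ is odd. The left column has color $1$ and the right column has color $2$. The rest of the bottom row has color $0$, and the rest of the top row has color $2$. The task is to find a unit square whose corners carry all three colors. Up to padding and renaming colors, this is the two-dimensional discrete Brouwer problem, which Chen and Deng~\cite{CD09} proved \PPAD-complete.

\subsection{Description of the Reduction}

\paragraph{High-level idea.} We first flatten $\kappa$ to a two-coloring of a line, in which color changes are paired by non-crossing arcs above and below the line. This is a two-page book embedding of the color boundaries, and any unpaired change reveals a solution. We then place the line on the diagonal of a landscape. Agent~1 draws the vertical half of each arc and agent~2 draws the horizontal half. Agent~3 has reversed profiles. As a result, the set $\{\mu>0\}$ is essentially the union of $\{d_1>0\}$ and $\{d_2>0\}$ above the diagonal, and their intersection below it. The arcs on one side thus do not disturb those on the other.

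\paragraph{Flattening the instance.} Let $\gamma(k,k')=-1$ for $(k,k')\in\{(0,2),(2,1),(2,2)\}$, and $\gamma(k,k')=+1$ for the other six pairs of colors. Inspection shows the following for distinct colors $k_1,k_2$ and any $k\in\{k_1,k_2\}$.
\begin{enumerate}
\item[(i)] $\gamma(k_1,k)\ne\gamma(k_2,k)$ only if $\{k_1,k_2\}=\{1,2\}$, and then $\gamma(1,k)=+1$ and $\gamma(2,k)=-1$.
\item[(ii)] $\gamma(k,k_1)\ne\gamma(k,k_2)$ only if $\{k_1,k_2\}=\{0,2\}$, and then $\gamma(k,0)=+1$ and $\gamma(k,2)=-1$.
\end{enumerate}
Two tokens sweep the grid in phases $r=0,\dots,N-1$. In phase $r$ they cross rows $r$ and $r+1$, rightwards if $r$ is even and leftwards if $r$ is odd. They start in the same column and take unit steps in turn. The color of a position is $\gamma(k,k')$, where $k$ is the $\kappa$-color under the token on the even row and $k'$ is the one under the token on the odd row. Each side column has a single $\kappa$-color, so the last position of a phase has the same color as the first position of the next. We obtain $M=2N^2$ steps and colors $c(0),\dots,c(M)$, with $c(0)=\gamma(1,1)=+1$ and $c(M)=\gamma(2,2)=-1$.

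Place step $p$ at the point $20p$. Let $n=20(M+1)$, and let $\bar c(t)=c(\min(M,\lfloor t/20\rfloor))$ for $t\in\range{0}{n}$. The point $i=20p$ is a \emph{jump} if $c(p-1)\ne c(p)$.

Each horizontal edge of a row $0<r<N$ is traversed twice, in phases $r-1$ and $r$ and in opposite directions. Join the points $i<j$ of these two steps by an \emph{arc} $(i,j)$, called \emph{upper} if $r$ is even and \emph{lower} if $r$ is odd. Different arcs have different endpoints. The arcs of one row are nested, and different rows of equal parity use different phases. Hence no two upper arcs cross, and no two lower arcs cross. An arc $(i,j)$ is \emph{used} if
\[
\bar c(i+1)=\bar c(j-1)\ne\bar c(i-1)=\bar c(j+1).
\]
We call these two values its \emph{inner} and \emph{outer} color.

\paragraph{The profiles.} Start with $a_1(t)=b_1(t)=a_2(t)=b_2(t)=t$ and an offset $o(t)=0$. For every used arc $(i,j)$, change the values at integers $t$ as follows:
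\[
\begin{array}{c|ccc}
 & |t-i|\le3 & |t-j|\le3 & |t-i|\le7\ \text{ or }\ |t-j|\le7\\\hline
\text{upper} & a_1(t)=j+4 & b_2(t)=i-4 & o(t)=2\\
\text{lower} & b_2(t)=j+4 & a_1(t)=i-4 & o(t)=-2
\end{array}
\]
Let $a_3(t)=o(t)-t$ and $b_3(t)=-t$. After linear interpolation,
\[
d_1=a_1(x)-y,\qquad d_2=x-b_2(y),\qquad d_3=y-x+o(x).
\]

\paragraph{The coloring.} Draw a used upper arc $e=(i,j)$ as the polygonal path through $(i,i)$, $(i,j)$, $(j,j)$, and put $\sigma_e(x,y)=\min(x-i,\,j-y)$. Draw a used lower arc through $(i,i)$, $(j,i)$, $(j,j)$, and put $\sigma_e(x,y)=\min(y-i,\,j-x)$. Let the \emph{tube} $T_e(\rho)$ consist of the points within $\ell_\infty$-distance $\rho$ of the path. The paths are pairwise disjoint and run along the grid $20\mathbb Z^2$, so the tubes $T_e(7)$ are pairwise disjoint. On $T_e(7)$ we have $|\sigma_e|\le7$.

Let $\chi(x,y)=\bar c(y)$ if $(x,y)$ lies in some tube $T_e(7)$ and the term involving $y$ attains the minimum in $\sigma_e$. Let $\chi(x,y)=\bar c(x)$ otherwise. In the first case $y$ is within $7$ of an endpoint of $e$, so $e$ can be found from $y$. Hence all entries are efficiently computable from $O(1)$ values of $\kappa$. We have defined a landscape, and we apply Lemma~\ref{lem:cake} to it.

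\subsection{Correctness of the Reduction}

\begin{claim}\label{clm:jump}
A jump that is not an endpoint of a used arc yields a square with all three colors.
\end{claim}

\begin{proof}
A step involves three grid points of one unit square: the ends of the traversed edge and the resting token. Suppose that these do not carry three colors, neither for the given step nor for the other step of its arc, if there is one. By (i) and (ii), the traversed edge has colors $\{1,2\}$ and lies in an even row, or has colors $\{0,2\}$ and lies in an odd row. Rows $0$ and $N$ contain no such edge, so the step belongs to an arc. Again by (i) and (ii), traversing the edge in the opposite direction makes the opposite jump. So the arc is used, a contradiction.
\end{proof}

The reflection $(x,y)\mapsto(n-x,n-y)$ exchanges the definitions of the profiles for upper and lower arcs, and negates every $d_i$. We use this symmetry in the next two claims.

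\begin{claim}\label{clm:core}
If $z\in T_e(7)$ and $|\sigma_e(z)|\le3$, then $|\mu(z)|\ge1$.
\end{claim}

\begin{proof}
Let $e=(i,j)$ be an upper arc and $z=(x,y)$. We show that two of the $d_i$ are at least $1$.

Suppose $\sigma_e=x-i$. Then $|x-i|\le3$ and $i-7\le y\le j+3$, so $d_1=j+4-y\ge1$ and $o(x)=2$. If $y\ge i+7$, then $d_3\ge1$. Otherwise $b_2(y)=y$, and so $d_2+d_3=2$.

Suppose $\sigma_e=j-y$. Then $|y-j|\le3$ and $i-3\le x\le j+7$, so $d_2=x-i+4\ge1$. If $x\le j-7$, then $d_3\ge4-2$. Otherwise $a_1(x)=x$ and $o(x)=2$, and so $d_1+d_3=2$.
\end{proof}

\begin{claim}\label{clm:far}
If $|x-y|\ge1$ and $|\mu(x,y)|<1$, then $(x,y)\in T_e(5)$ for some used arc $e$.
\end{claim}

\begin{proof}
Assume $y\ge x+1$. As $\mu>-1$, we have $d_1>-1$ or $d_2>-1$. If $d_1>-1$, then $a_1(x)>y-1\ge x$. This happens only if $|x-i|\le4$ for a used upper arc $(i,j)$, and then $a_1(x)\le j+4$ gives $x<y<j+5$. If $d_2>-1$, then $b_2(y)<x+1\le y$. This happens only if $|y-j|\le4$ for a used upper arc $(i,j)$, and then $b_2(y)\ge i-4$ gives $i-5<x<y$.
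\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppad}]
Lemma~\ref{lem:cake} provides a bichromatic cell containing a point $z=(x,y)$ with $|\mu(z)|<1$. Suppose that $z\in T_e(6)$ for a used arc $e$. By Claim~\ref{clm:core}, $|\sigma_e(z)|>3$. So all four corners of the cell lie in $T_e(7)$, and $\sigma_e$ has the same nonzero sign at all of them. But on $T_e(7)$, the coloring $\chi$ equals the inner color of $e$ where $\sigma_e>0$ and the outer color where $\sigma_e<0$. This contradicts the cell being bichromatic.

Thus $z$ lies in no tube $T_e(6)$, and $|x-y|<1$ by Claim~\ref{clm:far}. Each corner has color $\bar c(t)$ for some $t$ within $1$ of $x$ or $y$. As both colors occur, there is a jump $i$ with $|x-i|<2$ and $|y-i|<2$. It is not an endpoint of a used arc $e$, since otherwise $z\in T_e(6)$. Claim~\ref{clm:jump} finishes the proof.
\end{proof}

\section{An Upper Bound for the \MC Problem}

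\begin{theorem}\label{thm:pls}
\MC lies in \PLS, and hence in \CLS.
\end{theorem}

Membership in \PPAD follows from Theorem~\ref{thm:equiv}, so it suffices to treat \PLS.

\subsection{Description of the Algorithm}

\paragraph{High-level idea.} Suppose that the sides of a box are higher than all rows and columns through its interior. Then the zero set of $a(x)-b(y)$ can cross its boundary only next to the corners, so a parity that certifies a solution inside the box can be read off there. With an \NP oracle, we can pass to such a box of half the area by binary search. We then replace the oracle by lexicographic local search, a standard device from bounded arithmetic~\cite{BK94}. For this we must show that a run can fail only by exposing a wrong oracle answer.

\paragraph{Priorities and weights.} A \emph{line} is a column $x$, of height $a(x)$, or a row $y$, of height $b(y)$. Break ties by index to give all lines distinct \emph{ranks} in $\range{0}{U-1}$ that respect the heights, where $U=(2n+2)(H+1)$. The \emph{priority} of a line is its rank, except that the four boundary lines have priority $U$.

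A grid point is \emph{positive} if its column outranks its row, and \emph{negative} otherwise. A grid edge is \emph{mixed} if its endpoints have different signs. We will use the following property.
\begin{quote}
$(*)$ If an edge of a line $\ell$ lies between two lines of lower priority than $\ell$, then it is not mixed.
\end{quote}
Indeed, these two lines are not boundary lines. If $\ell$ is not one either, it outranks both. Otherwise $\ell$ has height $0$ or $H$, and is lower than both or higher than both.

Give an edge weight $1$ if it is mixed and has an endpoint of color $+1$, and weight $0$ otherwise. For a box $Q$ (a rectangle made of cells), let $\Phi(Q)$ be the total weight, modulo $2$, of the boundary edges of $Q$ that are incident to a corner of $Q$.

A cell $C$ with $\Phi(C)=1$ is a solution. It has an even number of mixed edges, hence a mixed edge of each weight, and so both signs and both colors occur in it. If one of the cells $[0,1]^2$ and $[n-1,n]^2$ is bichromatic, it is a solution as well, so assume that neither is. The boundary of the whole grid has exactly two mixed edges, one at $(0,0)$ and one at $(n,n)$. Their weights are $1$ and $0$, so the whole grid has $\Phi=1$.

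\paragraph{One round.} We are given a box $Q=[x_1,x_2]\times[y_1,y_2]$ with $\Phi(Q)=1$, initially the whole grid. Let $C$ be the cell with lower left corner $(\lfloor\frac{x_1+x_2}2\rfloor,\lfloor\frac{y_1+y_2}2\rfloor)$. If $\Phi(C)=1$, output $C$.

Otherwise let $Q_0=C$ and $Q_U=Q$. For $0<u<U$, the box $Q_u$ is determined by four \emph{calls}, one per side. A \emph{legal answer} to a call is a line between the corresponding sides of $C$ and $Q$, both included, that has priority at least $u$ or is the side of $Q$. The intended answer is the legal answer nearest to $C$, but we run the algorithm with arbitrary legal answers. A line \emph{refutes} an answer if it is a legal answer to the same call and is nearer to $C$.

Binary search finds a $u$ with $\Phi(Q_u)=0$ and $\Phi(Q_{u+1})=1$. We check that $Q_{u+1}$ arises from $Q_u$ by moving exactly one side outwards, and that the added box $Q'$ has $\Phi(Q')=1$. If a check fails, we \emph{abort}. Otherwise the next round starts with $Q'$.

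The box $Q'$ lies on one side of the central cell $C$, so it has at most half the area of $Q$. A run therefore makes at most $T=O(\log n\log U)$ calls, and either aborts or outputs a solution.

\subsection{Correctness of the Algorithm}

Given a run, let $\Lambda$ consist of the lines that carry a side of one of its boxes, together with the neighbors of these lines. This set has polynomial size.

\begin{lemma}\label{lem:run}
If no line of $\Lambda$ refutes an answer, then the run does not abort.
\end{lemma}

\begin{proof}
Call a box \emph{good} if each of its sides has higher priority than every line of $\Lambda$ through its interior. Let $\Phi^*$ of a box be the total weight, modulo $2$, of those boundary edges that lie between two lines of $\Lambda$. When a box is split in two, $\Phi^*$ is additive, because edges on the common side count twice. If a box is good and its sides occur in the run, then $\Phi^*=\Phi$ for it. Indeed, all edges at its corners are counted, and the other counted edges have weight $0$ by $(*)$.

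The whole grid is good. We show that a round starting with a good box $Q$ does not abort and that $Q'$ is good.

Consider a box $Q_w$ computed in this round. A line of $\Lambda$ through its interior has priority less than $w$, since otherwise it would refute an answer. Each side of $Q_w$ has priority at least $w$ or lies on a side of $Q$. Hence $Q_w$ is good. These statements also hold trivially for $w=0$ and $w=U$.

Each side of $Q_{u+1}$ is legal for the corresponding call defining $Q_u$. So $Q_u\subseteq Q_{u+1}$, which is also clear if $u=0$. A side of $Q_u$ that passes through the interior of $Q_{u+1}$ has priority at least $u$ and less than $u+1$. At most one line has priority $u$, and $Q_u\ne Q_{u+1}$. So exactly one side moves.

Three sides of $Q'$ lie on sides of the good box $Q_{u+1}$. The fourth has priority $u$, while all other lines of $\Lambda$ through the interior of $Q_{u+1}$ have priority less than $u$. Hence $Q'$ is good, and $\Phi(Q')=\Phi^*(Q_{u+1})-\Phi^*(Q_u)=1$.
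\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pls}]
The states of the local search are the runs. Encode a run by listing the distance of each answer from its cell $C$, padded with zeros to length $T$. Valid encodings are recognizable in polynomial time. The cost of a run is its encoding, read as a number in base $n+1$. The initial run answers every call with the side of $Q$.

If a run aborts, then by Lemma~\ref{lem:run} we can efficiently find an answer and a line that refutes it. Keep the earlier answers, replace this answer by the refuting line, and answer every later call with the side of the then current box. The new run has lower cost. Hence a local minimum does not abort, and it outputs a solution.
\end{proof}

\section{Lower Bounds for Identical Agents}

\subsection{The Optimal Query Bound}

\begin{theorem}\label{thm:query}
A deterministic algorithm for \Cake with three identical agents needs $\Omega(1/\eps)$ queries.
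\end{theorem}

\begin{proof}
We show that \MC needs $\Omega(n)$ queries for $H=5$. This suffices, since Lemma~\ref{lem:cake} then gives an $O(1)$-Lipschitz valuation with $\eps=\Theta(1/n)$. The instances hide a chain of marks that can only be discovered in order.

\emph{The instances.} Let $n=4g+2$, $G_0=\{0,1\}$, and $G_p=\range{4p-2}{4p+1}$ for $p\in[g]$. Column $x$ is in \emph{group} $p$ if $x\in G_p$, and row $y$ is in group $q$ if $n-y\in G_q$. Choose $K\ge1$ and \emph{marked} groups $0=p_0<\dots<p_K\le g$ of columns and $0=q_0<\dots<q_K\le g$ of rows. For $0<x,y<n$ let
\[
a(x)=\begin{cases}1&\text{if $x\in\{4p_i-1,4p_i\}$ for some $i$,}\\3&\text{otherwise,}\end{cases}
\qquad
b(y)=\begin{cases}4&\text{if $n-y\in\{4q_j-1,4q_j\}$ for some $j$,}\\2&\text{otherwise.}\end{cases}
\]
Put $I(x)=\max\{i:4p_i\le x\}$ and $J(y)=\max\{j:4q_j\le n-y\}$. Let $\chi(x,y)=+1$ if and only if $J(y)>I(x)$ and at least one of $x$ and $y$ is in a marked group. Then $\chi(0,0)=+1$ and $\chi(n,n)=-1$.

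\emph{The solution is unique.} Note that $I$ changes only between two columns of height $1$, and $J$ only between two rows of height $4$. Consider a cell $[x,x+1]\times[y,y+1]$ whose two ranges intersect.

If $a(x)\ne a(x+1)$ and $x+1<n$, then both columns are in one marked group and have height at most $3$. So $I$ and $J$ are constant on the cell, and it is monochromatic. Likewise, if $b(y)\ne b(y+1)$ and $y>0$, then both rows are in one marked group and have height at least $2$, and the cell is monochromatic.

Otherwise the range of $a$ is $\{1\}$, $\{3\}$ or $[3,5]$, and that of $b$ is $\{2\}$, $\{4\}$ or $[0,2]$. Only two combinations intersect. For $[3,5]$ and $\{4\}$ we have $I=K$, so all corners have color $-1$. For $\{1\}$ and $[0,2]$ we have $y=0$, $J=K$ and $x=4p_i-1$, and the cell is bichromatic exactly if $i=K$. So the only solution is $[4p_K-1,4p_K]\times[0,1]$.

\emph{The adversary.} The $t$-th query involves at most one column and one row. The adversary declares their groups unmarked, unless they are already marked. It then chooses $p_t$ and $q_t$ as the first undeclared groups after $p_{t-1}$ and $q_{t-1}$.

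This determines the answer, whatever marks are added later. That is clear for queries to $a$ and $b$, and for $\chi(x,y)$ if neither group is marked. If $x$ is in a marked group, then $I(x)\le t-1$ is known, and $J(y)>I(x)$ holds exactly if $4q_{I(x)+1}\le n-y$. If $y$ is in a marked group, then $J(y)\le t-1$ is known, and $J(y)>I(x)$ holds exactly if $x<4p_{J(y)}$.

We always have $p_t,q_t\le2t$. After $1\le t<g/2$ queries, there are thus consistent instances with $K=t$ and with $K=t+1$, and their solutions differ.
\end{proof}

\subsection{Crossing Curves from Few Lines}

\begin{theorem}\label{thm:few}
\few reduces to \JC.
\end{theorem}

\paragraph{High-level idea.} As in~\cite{HMR26}, each curve follows its own row and leaves it only at nodes that lie on a line. At such a node, the red curve avoids the blue one by going back to the predecessor and passing underneath. The new ingredient is that it treats the nodes of other lines that it meets on the way recursively. The number of parallel lines bounds the depth of the recursion.

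\paragraph{Description of the reduction.} Assume that the root is active. Number the nodes $0,\dots,n-1$ level by level, where $n=N^2$, and call a node a \emph{gate} if it is incident to an edge. Let $D>3n$ be a power of two.

For gates $q<p$ we define red \emph{detours} $R_r(q,p)$ from $(3p,2)$ to $(3p+2,2)$. The detour $R_0(q,p)$ goes straight. For $r\ge1$, let $W$ be the walk along row $2$ from $(3q+2,2)$ to $(3p,2)$ that takes the detour $R_{r-1}(q,w)$ at every gate $w$ with $q<w<p$. Then $R_r(q,p)$ follows $W$ backwards, descends to row $0$, moves right to column $3p+2$, and ascends to row $2$.

For gates $p<q$ we define blue detours $B_r(q,p)$ from $(3p+1,1)$ to $(3p+3,1)$. Again $B_0(q,p)$ goes straight. For $r\ge1$, let $W'$ be the walk along row $1$ from $(3p+3,1)$ to $(3q+1,1)$ that takes the detour $B_{r-1}(q,w)$ at every gate $w$ with $p<w<q$. Then $B_r(q,p)$ ascends to row $3$, moves right to column $3q+1$, descends to row $1$, and follows $W'$ backwards.

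The red curve passes through $(0,0)$, $(2,0)$, $(2,2)$, $(D-1,2)$, $(D-1,D-1)$ along straight segments, except that it takes the detour $R_{2k}(q,p)$ at every gate $p$ that has a predecessor $q$. The blue curve passes through $(0,D-1)$, $(0,3)$, $(1,3)$, $(1,1)$, $(D-1,1)$, $(D-1,0)$, and takes the detour $B_{2k}(q,p)$ at every gate $p$ that has a successor $q$.

By letting the curves wait, we give every detour of index $r$ exactly $T_r$ time steps, where $T_0=2$ and $T_r=n(T_{r-1}+1)+3n+4$. The same time is reserved at nodes where no detour is taken. The position at a given time is then found by descending the recursion, with $O(k)$ evaluations of $S$ and $P$. As $\log T_{2k}=O(k\log n)$, the reduction takes polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
The curves are continuous and have the correct endpoints. Apart from its final ascent, the red curve stays on rows $0$ and $2$ and on the points $(3p+2,1)$ for gates $p$. Apart from its initial and final descents, the blue curve stays on rows $1$ and $3$ and on the points $(3p+1,2)$ for gates $p$. So the curves can meet only at $(3p+1,2)$ or $(3p+2,1)$ for a gate $p$.

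In the first case the red curve is going straight through the gate $p$, and its timestamp tells us why. One possibility is that $p\ne0$ has no predecessor, so that $p$ is a source. The other is that the curve is inside nested detours $R_{2k}(q,p_0),R_{2k-1}(q,p_1),\dots,R_0(q,p_{2k})$, where $q$ is the predecessor of $p_0$. The gates $p_0>\dots>p_{2k}$ all exceed $q$, so they lie on two levels, and $k+1$ of them share a level. Either one of these is a sink, or they are all active. Both outcomes are solutions.

In the second case the blue curve is going straight through $p$. Then $p$ is a sink, or the same argument gives $k+1$ gates on one level.
\end{proof}

\subsection{Two Lines Are Harder Than One}

\begin{theorem}\label{thm:sep}
A black-box reduction of depth $d$ from \few with $k=2$ on $[N]^2$ to \ueopl on $[N']^2$ satisfies $d^2\log N'=\Omega(N)$.
\end{theorem}

We adapt the gluing argument with which G\"o\"os et al.~\cite{GHJ24b} separate \UEOPL from \CLS. It is combined with the classical way of turning pairwise conflicting certificates into a decision tree~\cite{BI87}. Suppose that $N$ is large and that $d^2\log N'\le cN$ for a small constant $c>0$.

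\paragraph{Views.} We consider only inputs in which every pointer other than $\bot$ is matched by a pointer back, and which contain the \emph{base path} $(1,1),(2,1),\dots,(\lfloor N/4\rfloor,1)$. A query to a node reveals both its pointers and the matching pointers of its neighbors. A \emph{view} is a partial assignment to the pointers that contains the base path and is closed under matching. A node is \emph{touched} if it is incident to an edge of the view. A view is \emph{$t$-thin} if every level has at most $t$ touched nodes, and every node other than the root with a pointer $\bot$ has both pointers $\bot$. It is \emph{clean} if it is $1$-thin and touches no level above $N/2$.

For $t\in\{1,2\}$, an adversary can keep a view $t$-thin as follows. It declares an untouched queried node isolated. Suppose that a touched queried node $v$ lacks a successor. If the next level has a touched node without a predecessor, the adversary joins $v$ to it. Otherwise all touched nodes on that level have predecessors other than $v$, so there are at most $t-1$ of them, and $v$ is joined to a fresh node. Predecessors are handled in the same way. This works as long as fresh nodes remain and the root is the only touched node on levels $1$ and $N$. Each query extends the range of levels touched off the base path by at most one in each direction.

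Such an adversary \emph{defeats} any tree that translates a solution back. Namely, it answers the queries of the tree and then queries to the at most three nodes in the output. After setting all remaining pointers to $\bot$, we have an input on which this output is not a solution.

Whether a node of the \ueopl instance is active is decided by $2d$ queries. A \emph{certificate} for the node is a clean view formed by the base path and the answers along an accepting branch. Outside the base path it assigns at most $8d$ pointers. Two views \emph{conflict} if they assign different values to some pointer.

\begin{claim}\label{clm:conflict}
Any two distinct certificates for nodes on the same level conflict.
\end{claim}

\begin{proof}
Two certificates for the same node come from different branches of one tree, so they conflict. Suppose that certificates for two different nodes do not conflict. Their union is a $2$-thin view, and its touched nodes off the base path lie on levels between $N/4$ and $N/2$. For every input extending it, the two nodes form a solution of \ueopl. The adversary with $t=2$ can answer $d+3$ more queries, and so it defeats the tree that translates this solution back. This contradicts the correctness of the reduction.
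\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We play against the adversary with $t=1$, starting from the base path. The view stays clean for $N/4$ queries.

To \emph{test} a level $r$ of the \ueopl instance, repeatedly pick a certificate for that level that does not conflict with the current view, and query all $O(d)$ nodes whose pointers it assigns outside the base path. Stop when the view contains a certificate for level $r$ (\emph{success}) or conflicts with all of them (\emph{failure}). By Claim~\ref{clm:conflict}, each iteration reveals a new pointer of every other certificate that did not yet conflict with the view. So a test takes $O(d)$ iterations and $O(d^2)$ queries.

First evaluate the root of the \ueopl instance. If it is inactive, it is a solution. Otherwise level $1$ succeeds, while level $N'$ fails because it has no active nodes. Binary search finds a level $r$ that succeeds such that level $r+1$ fails. Evaluate the successor of the active node found on level $r$. If it were active, the view would contain a certificate for level $r+1$, which is impossible. So it is a sink.

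In both cases we hold a solution of \ueopl after $O(d^2\log N')$ queries. For small $c$ the adversary can still answer $d+3$ more, and so it defeats the tree that translates this solution back. This contradiction completes the proof.
\end{proof}

\end{document}
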